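\documentclass[11pt]{article}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{The period map for smooth 4-manifolds is a trivial bundle}
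\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The self-dual harmonic $2$-forms of a Riemannian metric on a closed oriented $4$-manifold span a maximal positive subspace of the second cohomology. Scaduto proved that the resulting period map has dense image, and is onto when $b^+=1$. We show that for every $4$-manifold it is a topologically trivial fibre bundle over the whole positive Grassmannian, with fibre Hilbert space. Thus the metrics with any given period form a non-empty contractible space. The same holds for metrics prescribed outside a connected open set, over an image which we determine exactly. In general the trivialization cannot be smooth.
\end{abstract}

\section{Introduction}

Throughout, $X$ is a smooth $4$-manifold which is closed, connected and oriented. Its de Rham cohomology $H^2(X)$ carries the intersection form, of signature $(b^+,b^-)$. Let $\Gr^+(H^2(X))$ be the space of $b^+$-dimensional subspaces on which this form is positive definite. It is diffeomorphic to $\R^{b^+b^-}$. A metric $g$ splits $H^2(X)$ into the spaces $\cH^+_g$ and $\cH^-_g$ of self-dual and anti-self-dual harmonic forms. With $\Met(X)$ the space of smooth metrics in the $C^\infty$ topology, the \emph{period map} is
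\[
\Pi_X:\Met(X)\longrightarrow \Gr^+(H^2(X)),\qquad g\longmapsto \cH^+_g .
\]

The conjecture that $\Pi_X$ is onto appears, for $b^+=1$, in Katz's work on conformal systoles \cite{katz}; see \cite{scaduto} for the general form. When $b^+=1$, results of Li and Liu \cite{liliu} give surjectivity for minimal symplectic manifolds, and near-symplectic forms \cite{gk,adk} give density of the image. Scaduto \cite{scaduto} proved, by stretching metrics along hypersurfaces, that the image is dense for every $X$ and that $\Pi_X$ is onto if $b^+=1$ or $b^-=1$. The $4$-torus and the $K3$ surface are treated in \cite{morelli}. Our first result determines $\Pi_X$ up to homeomorphism. Write $\ell^2$ for separable Hilbert space.

\begin{theorem}\label{thm:main}
For every smooth, closed, connected, oriented $4$-manifold $X$ there is a homeomorphism
\[
\Met(X)\cong \Gr^+(H^2(X))\times \ell^2
\]
which carries $\Pi_X$ to the projection onto the first factor.
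\end{theorem}

In particular $\Pi_X$ is an open, surjective Hurewicz fibration with contractible fibres, and a continuous global section passes through every metric. Two metrics with the same period can be joined without moving the period. One cannot replace ``homeomorphism'' by ``diffeomorphism'', since $\Pi_X$ can have critical points; see Example \ref{ex:crit}.

Here is the idea of the proof. Given $H$, represent bases of $H$ and $H^\perp$ by closed forms. After adding exact forms, their wedge products are concentrated in small boxes of finitely many standard types. Two boxes of the same type and opposite orientation cancel by folding, and what remains is nearly self-dual or anti-self-dual for some metric. To do this in families, we divide $X$ into many connected, evenly spread regions, and arrange that only a few are in the middle of a modification at any parameter value. The remaining error is removed on two balls set aside in advance. A separate argument, with high-frequency perturbations, moves the period near a critical point. The resulting lifting property is then converted into a trivialization.

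The construction is local, and gives our second result. Let $C\subsetneq X$ be a closed set and $g_0$ a metric on $X$. Write $\Met(X,C)$ for the space of metrics equal to $g_0$ on $C$. Let $G_C$ be the set of $H\in\Gr^+(H^2(X))$ with the following property: every non-zero $w\in H$ (resp.\ $w\in H^\perp$) has a smooth closed representative $\omega$ which is $g_0$-self-dual (resp.\ anti-self-dual) on $C$ and satisfies
\begin{equation}\label{eq:GC}
\int_C|\omega|^2_{g_0}\vol_{g_0}<|w^2| .
\end{equation}
The period of any metric in $\Met(X,C)$ lies in $G_C$, because a non-zero harmonic form cannot vanish on $X\setminus C$. There is no other obstruction.

\begin{theorem}\label{thm:rel}
Suppose $X\setminus C$ is connected. Then $G_C$ is open, it is the image of $\Met(X,C)$ under $\Pi_X$, and there is a homeomorphism $\Met(X,C)\cong G_C\times\ell^2$ which carries $\Pi_X$ to the projection.
\end{theorem}

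Theorem \ref{thm:main} is the case $C=\emptyset$. We also learn on which parts of $X$ the metric can be frozen without losing any periods.

\begin{corollary}\label{cor:frozen}
Let $b^+,b^->0$, and let $C\subsetneq X$ be a compact codimension zero submanifold with connected complement. Then $\Pi_X$ maps $\Met(X,C)$ onto $\Gr^+(H^2(X))$ if and only if the restriction $H^2(X)\to H^2(C)$ is zero.
\end{corollary}

Several ideas below come from earlier work. We describe conformal structures and their self-dual forms as in \cite{dk,ds}. Cancelling oppositely oriented pieces along arcs is modelled on White's treatment of least-area maps \cite{white}; it takes the place of the removal of intersection points of surfaces in \cite{scaduto}. The use of a very indefinite Hessian to prove openness at a critical point is familiar from control theory \cite{as}. The last step is a fibrewise variant of Toru\'nczyk's method of regular retractions \cite{tor}; compare \cite{tw}. The results of \cite{scaduto} extend to dimension $4k$, whereas we treat only dimension four.

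\medskip
\noindent\textbf{Families of 4-manifolds}

\smallskip
\noindent In gauge theory for families, the location of reducible solutions is governed by the bundle of self-dual harmonic forms. Theorem \ref{thm:main} shows that this bundle can be placed at will.

\begin{corollary}\label{cor:families}
Consider a bundle over a CW complex with fibre $X$ and structure group $\mathrm{Diff}^+(X)$. Every maximal positive subbundle of the associated bundle with fibre $H^2(X)$ is the bundle $\cH^+$ of a continuous family of fibrewise metrics. Any two families inducing this subbundle are homotopic through such families.
\end{corollary}

\noindent\textbf{Outline\;\;} Section \ref{sec:deform} contains background and the local lifting result, Proposition \ref{prop:local}, whose proof is deferred to Appendix \ref{app}. In Section \ref{sec:families} we lift discs of periods to discs of metrics. The theorems and corollaries are proved in Section \ref{sec:trivial}.

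\section{Deforming self-dual forms}\label{sec:deform}

Fix $C$ and $g_0$ as in Theorem \ref{thm:rel}, and put $\M=\Met(X,C)$ and $\Pi=\Pi_X|_\M$. The space $\M$ is convex, and is open in a closed affine subspace of a separable Fr\'echet space. We identify $\Gr^+(H^2(X))$ with $\R^{b^+b^-}$, and assume $b^+,b^->0$ except in Section \ref{sec:trivial}. Harmonic representatives depend continuously on the metric in the $C^\infty$ topology. A harmonic form which vanishes to infinite order at a point is zero \cite{aks}.

Fix a metric $g$, with splitting $\Lambda^2=\Lambda^+\oplus\Lambda^-$. Conformal structures on $X$ correspond bijectively to sections $\mu$ of $\Hom(\Lambda^+,\Lambda^-)$ of pointwise operator norm less than $1$, the new bundle of self-dual forms being the graph of $\mu$ \cite[\S1.1]{dk}. Write $g[\mu]$ for the metric in this class with the same volume form as $g$. It depends smoothly and pointwise on $(g,\mu)$, and $g[0]=g$.

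\begin{lemma}\label{lem:convex}
For a fixed $2$-form $\omega$, the $4$-forms $|\omega^\pm|^2\vol$, computed with $g[\mu]$, are convex functions of $\mu$.
\end{lemma}

\begin{proof}
The anti-self-dual forms of $g[\mu]$ are the forms $\eta=\zeta+\mu^*\zeta$ with $\zeta\in\Lambda^-$. The form $|\omega^-|^2\vol$ for $g[\mu]$ is the maximum over $\zeta$ of
\[
-2\omega\wedge\eta+\eta\wedge\eta=-2\omega\wedge(\zeta+\mu^*\zeta)+(|\mu^*\zeta|^2_g-|\zeta|_g^2)\vol_g,
\]
which is convex in $\mu$. The form $|\omega^+|^2\vol$ differs from it by $\omega\wedge\omega$.
\end{proof}

By Hodge theory, $L^2(\Lambda^-)$ is the orthogonal sum of $\cH_g^-$ and the closure of the forms $d^-a$. By Stokes' theorem, $\|d^+a\|=\|d^-a\|$. So there is an operator
\[
S=S_g:L^2(\Lambda^-)\to L^2(\Lambda^+),\qquad S(d^-a)=d^+a,\quad S|_{\cH^-_g}=0,\quad \|S\|\le1 .
\]
Equivalently, $S\zeta$ is twice the self-dual part of the orthogonal projection of $\zeta$ to the closure of the exact forms. Hence $S_g$ is norm continuous in $g$. For every $\zeta$ the form $\zeta+S\zeta$ is closed, and its class is the harmonic part of $\zeta$, which lies in $\cH_g^-$.

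Let $\alpha$ be a smooth closed $2$-form, and set
\begin{equation}\label{eq:solve}
\zeta=(1-\mu S)^{-1}(\mu\alpha^+-\alpha^-),\qquad \widetilde\alpha=\alpha+\zeta+S\zeta .
\end{equation}
Then $\widetilde\alpha$ is closed and $\widetilde\alpha^-=\mu\widetilde\alpha^+$. So $\widetilde\alpha$ is a self-dual harmonic form for $g[\mu]$, smooth by elliptic regularity. Taking $\alpha\in\cH^+_g$, we see that $\Pi_X(g[\mu])$ is the graph of the map $\cH_g^+\to\cH_g^-$ given by the bilinear form
\begin{equation}\label{eq:Z}
Z_g(\mu)(\alpha,\beta)=\langle(1-\mu S)^{-1}\mu\alpha,\beta\rangle
=\langle\mu\alpha,\beta\rangle+\sum_{n\ge0}\langle(S\mu)^nS\mu\alpha,\mu^*\beta\rangle .
\end{equation}
Here $\beta\in\cH_g^-$ and the brackets are $L^2$ inner products.

Let $\alpha_i$ and $\beta_j$ be bases of $\cH_g^+$ and $\cH_g^-$. We call $g$ \emph{regular on} $B\subset X$ if the pointwise products $\alpha_i\otimes\beta_j$ are linearly independent as sections of $\Lambda^+\otimes\Lambda^-$ over $B$. By \eqref{eq:Z}, the derivative of $\Pi_X$ at $g$ is onto exactly when $g$ is regular on $X$. By unique continuation, every metric is regular on $X$ if $b^+=1$ or $b^-=1$.

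\begin{example}\label{ex:crit}
Let $X=\Sigma\times\Sigma'$ be a product of Riemann surfaces of genera at least $2$ and $1$, with a product metric. Take independent holomorphic $1$-forms $a_1,a_2$ on $\Sigma$, and a holomorphic $1$-form $a\neq0$ on $\Sigma'$. The closed forms $a_i\wedge a$ are self-dual and the closed forms $a_i\wedge\bar a$ are anti-self-dual. The element
\[
(a_1\wedge a)\otimes(a_2\wedge\bar a)-(a_2\wedge a)\otimes(a_1\wedge\bar a)
\]
of the complexification of $\cH^+_g\otimes\cH^-_g$ is non-zero. It vanishes at every point of $X$, because $a_1$ and $a_2$ are pointwise proportional. So $g$ is a critical point of $\Pi_X$, and no differentiable local section passes through it. (The statement in \cite[\S4]{lebrun} that there are no critical points therefore needs a hypothesis such as $b^+=1$. The openness result deduced there is unaffected.)
\end{example}

The next result replaces the implicit function theorem at such points.

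\begin{prop}\label{prop:local}
Let $B\subset X\setminus C$ be a closed coordinate ball. Every compact subset of $\M$ has a neighbourhood $O$ for which there are $\epsilon_0>0$ and a continuous map
\[
\Theta:\{(g,\epsilon,H)\;:\;g\in O,\ 0\le\epsilon\le\epsilon_0,\ |H-\Pi(g)|\le\epsilon^3\}\longrightarrow\M
\]
such that $\Pi\,\Theta(g,\epsilon,H)=H$, $\Theta(g,0,\Pi(g))=g$, and $\Theta(g,\epsilon,H)$ is regular on $B$ for $\epsilon>0$.
\end{prop}

The proof, in Appendix \ref{app}, is independent of Sections \ref{sec:families} and \ref{sec:trivial}. Taking $\epsilon=|H-\Pi(g)|^{1/3}$ gives a continuous local section of $\Pi$ through every $g\in\M$. In particular $\Pi(\M)$ is open.

\section{Metric families and cancellation}\label{sec:families}

In this section we prove the following.

\begin{prop}\label{prop:disc}
Let $D$ be a closed disc of dimension $n\ge0$ and let $h:D\to G_C$ be continuous. Every continuous lift $\partial D\to\M$ of $h|_{\partial D}$ extends to a continuous lift $D\to\M$ of $h$.
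\end{prop}

The case $n=0$ says that $\Pi(\M)=G_C$. Subsection \ref{sub:defect} introduces a measure of the failure of self-duality. We make it small for one collection of forms in Subsection \ref{sub:cancel}, small in families in Subsection \ref{sub:approx}, and zero in Subsection \ref{sub:exact}.

\subsection{The defect}\label{sub:defect}

Put $b=b^++b^-$. Let $J$ be the diagonal matrix with entries $J_i=1$ for $i\le b^+$ and $J_i=-1$ for $b^+<i\le b$. A \emph{tuple} is a list $\omega=(\omega_1,\dots,\omega_b)=\sum e_i\omega_i$ of $2$-forms, and $\omega\wedge\omega$ is the matrix $(\omega_i\wedge\omega_j)$. Define
\[
\delta_g(\omega)=\Big(\sum_{i\le b^+}|\omega_i^-|_g^2+\sum_{i>b^+}|\omega_i^+|_g^2\Big)\vol_g,\qquad \delta(\omega)=\inf_g\delta_g(\omega),
\]
where the infimum is pointwise. For an $L^2$ tuple, the integrals of these forms over $U$ are written $\Delta_g(\omega,U)$ and $\Delta(\omega,U)$. We call the latter the \emph{defect}. All of these are unchanged when $O(b^+)\times O(b^-)$ acts on tuples. For any metric, $0\le\delta(\omega)\le|\omega|^2\vol$. Shrinking the metric in the direction of a tangent vector $v\neq0$ therefore shows that, at any point,
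\begin{equation}\label{eq:kernel}
\iota_v\omega_1=\dots=\iota_v\omega_b=0\quad\Longrightarrow\quad\delta(\omega)=0 .
\end{equation}

\begin{lemma}\label{lem:inf}
Let $U\subset X$ be open and let $g$ be a metric. Then $\Delta(\omega,U)$ is the infimum of $\Delta_{g'}(\omega,U)$ over smooth metrics $g'$ equal to $g$ outside a compact subset of $U$. In particular, $\Delta(\cdot,U)$ is upper semicontinuous on $L^2$.
\end{lemma}

\begin{proof}
Choose smooth sections $\mu_1,\mu_2,\dots$ of norm less than $1$ whose values are dense in the unit ball of every fibre. Then $\min_{j\le N}\delta_{g[\mu_j]}(\omega)$ decreases to $\delta(\omega)$ as $N\to\infty$. This minimum equals $\delta_{g[\mu]}(\omega)$ for a measurable $\mu$ with $\sup|\mu|<1$. Approximate $\mu$ almost everywhere on $U$ by smooth sections with compact support in $U$ and the same bound, and use dominated convergence.
\end{proof}

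A smooth closed tuple $\omega$ is \emph{admissible} on a closed set $A$, for the metric $g$, if
\[
\int_X\omega\wedge\omega=J,\qquad \delta_g(\omega)=0\ \text{ on }A,\qquad E_A(\omega):=\Big(\int_A\langle\omega_i,\omega_j\rangle\vol_g\Big)<I
\]
as symmetric matrices. For fixed cohomology classes $[\omega_i]$ this is a convex condition. The harmonic forms in orthonormal bases of $\cH_g^+$ and $\cH^-_g$ make a tuple which is admissible on every $A\ne X$, by unique continuation.

Let $\cQ$ be the closed cone of block diagonal symmetric matrices whose first block, of size $b^+$, is positive semidefinite and whose second block is negative semidefinite. If $\omega$ is admissible on $A$, then
\begin{equation}\label{eq:cone}
\int_{X\setminus A}\omega\wedge\omega=J(I-E_A(\omega))\in\cQ .
\end{equation}
Distances between matrices are measured in the Hilbert--Schmidt norm.

\subsection{Cancellation}\label{sub:cancel}

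For $U$ open, let $\cE(U)$ be the $L^2$ closure of the tuples $da$, with $a$ smooth and compactly supported in $U$. We will use the disc theorem \cite[Ch.~8, \S3]{hirsch}. It says that two finite lists of disjoint embeddings of the closed $4$-ball in a connected oriented $4$-manifold, with matching orientations, differ by a compactly supported diffeomorphism isotopic to the identity.

\begin{lemma}\label{lem:cancel}
There is a constant $K$, depending only on $b$, with the following property. Let $[0,1]^4\subset X$ be an oriented coordinate cube, and let $\omega$ be a smooth closed tuple whose Euclidean norm on the cube is at most $L$, where $L\ge1$. Let $U\subset(0,1)^4$ be non-empty, open and connected, and let $\eta>0$. Then there is a continuous path $\xi_t\in\cE(U)$, $0\le t\le1$, with $\xi_0=0$ and
\[
\Delta(\omega+\xi_t,U)<KL^2\vol(U),\qquad
\Delta(\omega+\xi_1,U)<K\dist\Big(\int_U\omega\wedge\omega,\cQ\Big)+\eta .
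\]
\end{lemma}

\begin{proof}
Put $T=\int_U\omega\wedge\omega$. Acting by $O(b^+)\times O(b^-)$, we may assume that the point of $\cQ$ nearest to $T$ is diagonal. It suffices to obtain an error $O(\eta)$ as $\eta\to0$, with $\omega$ and $U$ fixed.

\medskip
\noindent\textbf{Step 1: separating the coefficients.}
Index the $6b$ coefficients of a tuple by $\nu=(i,p,q)$ with $p<q$. Choose smooth $1$-periodic functions $\rho_\nu:\R\to[0,12b]$ of mean $1$ with disjoint supports. We ask that, in each period, they are locally constant outside finitely many intervals of total length $\eta$. Let $R_\nu$ be a periodic primitive of $\rho_\nu-1$. For $N\ge1$ the $1$-form
\[
\sigma_\nu=N^{-1}\big(R_\nu(Nx_p)\rho_\nu(Nx_q)\,dx_q-R_\nu(Nx_q)\,dx_p\big)
\]
has size $O(1/N)$, and $d\sigma_\nu=(\rho_\nu(Nx_p)\rho_\nu(Nx_q)-1)\,dx_p\wedge dx_q$.

For small $\ell$, choose finitely many disjoint cubes of side $\ell$ in $U$. In each take a cutoff $\chi$ with $|d\chi|=O(1/\eta\ell)$, equal to $1$ on a subcube, so that the subcubes fill $U$ up to measure $O(\eta)$. On one of these cubes write
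\[
\omega=\sum_\nu c_\nu e_i\,dx_p\wedge dx_q+d\vartheta,
\]
where the constants $c_\nu$ are the coefficients at the centre and $|\vartheta|=O(\ell^2)$. Put $a=\sum c_\nu e_i\sigma_\nu-\vartheta$ and
\[
\omega'=\omega+d(\chi a)=(1-\chi)\omega+\chi\sum_\nu c_\nu\rho_\nu(Nx_p)\rho_\nu(Nx_q)\,e_i\,dx_p\wedge dx_q+d\chi\wedge a .
\]
Do this in every cube. Taking $\ell$ small and then $N$ large, we get $|\omega'|\le K_0L$ with $K_0$ depending only on $b$. By Stokes' theorem, $\int_U\omega'\wedge\omega'=T$.

Two terms of the last sum can be non-zero at the same point only if their pairs $\{p,q\}$ are disjoint. So, up to measure $O(\eta)$, the set $U$ is a finite disjoint union of open boxes on each of which $\omega'$ is constant and of one of two kinds. In the first kind at most one coefficient is non-zero. Then $\omega'\wedge\omega'=0$, and $\delta(\omega')=0$ by \eqref{eq:kernel}. In the second kind there are affine coordinates $y$ in which
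\begin{equation}\label{eq:box}
\omega'=e_i\,dy_1\wedge dy_2+e_j\,dy_3\wedge dy_4,\qquad i\le j .
\end{equation}
We say that such a box has type $(i,j)$, and give it the sign of the orientation defined by $y$.

\medskip
\noindent\textbf{Step 2: pairing.}
Let $v^\pm_{ij}$ be the total $y$-volume of the boxes of type $(i,j)$ and sign $\pm$. Then
\[
T_{ij}=v_{ij}^+-v_{ij}^-+O(\eta)\quad(i<j),\qquad T_{ii}=2(v_{ii}^+-v_{ii}^-)+O(\eta).
\]
The Euclidean metric in the coordinates $y$ shows that $\delta(\omega')\le2|dy|$ on a box \eqref{eq:box}, and that $\delta(\omega')=0$ if $i=j$ and the sign is $J_i$.

For each type, nearly fill the boxes with small $y$-cubes of one size, and pair as many positive cubes with negative cubes as possible. Nearly fill all these cubes with the same finite pattern of disjoint closed round balls. We obtain finitely many pairs $Q,Q'$ of balls, all disjoint, covering $y$-volume at least $\min(v_{ij}^+,v_{ij}^-)-\eta$ of each type and sign. For each pair, an orientation-reversing affine map carries a neighbourhood of $Q$ to one of $Q'$ and preserves $\omega'$. If $U'$ is the complement in $U$ of all the balls, then
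\begin{equation}\label{eq:rest}
\Delta(\omega',U')\le2\sum_{i<j}|T_{ij}|+\sum_i\max(0,-J_iT_{ii})+O(\eta)\le K\dist(T,\cQ)+O(\eta).
\end{equation}

\medskip
\noindent\textbf{Step 3: folding.}
Let $\tau$ be the reflection $(x_1,x')\mapsto(-x_1,x')$ of $\R^4$. Since $U$ is connected, the disc theorem gives disjoint charts $\R^4\to U$, one for each pair, in which $Q,Q'$ are the unit balls about $(\pm2,0)$ and the map between their neighbourhoods is $\tau$. We work in all these charts at once.

Write $\omega'=d\theta$ in the chart. Near $Q'$ the form $\theta-\tau^*\theta$ is closed, hence exact. After changing $\theta$ by an exact form supported near $Q'$, we have $\theta=\tau^*\theta$ near $Q\cup Q'$. Let $\gamma$ be the segment joining the centres. It has codimension three, so there are compactly supported functions $\chi$, equal to $1$ near $\gamma$, with $\|\chi\|_{L^2}+\|d\chi\|_{L^2}$ arbitrarily small. We take their supports in a fixed compact set. Put
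\[
\theta'=\theta+\tfrac12\chi(\tau^*\theta-\theta),\qquad \omega''=d\theta',
\]
and let $\omega''=\omega'$ outside the charts. Then $\omega''$ is as close to $\omega'$ in $L^2$ as we wish. By Lemma \ref{lem:inf} we may assume that \eqref{eq:rest} holds for $\omega''$. Also, $\theta'$ is $\tau$-invariant on a small metric neighbourhood $W$ of $Q\cup\gamma\cup Q'$.

Choose a cube $V=(-c,c)^4\subset W$. The set $W\cap\{x_1>0\}$ is connected, so it has a compactly supported diffeomorphism taking $Q$ into $V$. Extend this to $\R^4$ so that it commutes with $\tau$, and use it to change the chart. We may thus assume that $Q\cup Q'\subset V$ and that $\theta'$ is $\tau$-invariant on $V$. Choose $f\in C^\infty_c((-c,c)^3)$ with $0\le f<c$ and $Q\cup Q'\subset\{|x_1|<f(x')\}$. Define Lipschitz maps
\[
\Phi_t:V\to V,\qquad \Phi_t(x_1,x')=\big(\max(|x_1|,tf(x')),\,x'\big),\qquad 0\le t\le1.
\]
Where $|x_1|>tf(x')$ we have $\Phi_t^*\theta'=\theta'$, by invariance. So $\Phi_t^*\theta'-\theta'$ is bounded and compactly supported, and its distributional derivative is the bounded tuple $\Phi_t^*\omega''-\omega''$. Mollifying shows that this tuple lies in $\cE(U)$. It is $L^2$ continuous in $t$ by dominated convergence, and vanishes at $t=0$. Where $|x_1|<tf(x')$ the map $\Phi_t$ is independent of $x_1$, so $\delta(\Phi_t^*\omega'')=0$ there by \eqref{eq:kernel}.

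The path $\omega+\xi_t$ runs linearly from $\omega$ to $\omega''$, and then follows $\Phi_t^*\omega''$. On the linear part the defect is at most the squared $L^2(U)$ norm, which is less than $KL^2\vol(U)$ for suitable $K$. On the second part the defect does not increase. At the end it is at most $\Delta(\omega'',U')$, which is bounded by \eqref{eq:rest}.
\end{proof}

\subsection{Approximate solutions in families}\label{sub:approx}

\begin{prop}\label{prop:approx}
Let $A\subsetneq X$ be closed, with $Y=X\setminus A$ connected. Let $(g_s,\omega_s)_{s\in D}$ be a continuous family of metrics and tuples, with $\omega_s$ admissible on $A$ for $g_s$. Suppose $\Delta_{g_s}(\omega_s,X)=0$ for $s\in\partial D$. Then for every $\epsilon>0$ there is a continuous family $(g_s',\omega_s')$ of metrics and smooth closed tuples with
\[
[\omega'_s]=[\omega_s],\qquad \Delta_{g'_s}(\omega_s',X)<\epsilon,
\]
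which agrees with $(g_s,\omega_s)$ on $A$ for all $s$, and on $X$ for $s\in\partial D$.
\end{prop}

\begin{proof}
Let $\eta=\epsilon/(3K+3)$. Finitely many disjoint balls fill $Y$ up to arbitrarily small measure, and by the disc theorem they lie in a single coordinate cube. So there is an oriented coordinate cube $[0,1]^4\subset Y$ such that the integral of $|\omega_s|^2_{g_s}$ over the rest of $Y$ is less than $\eta$ for all $s$. By \eqref{eq:cone}, the integral of $\omega_s\wedge\omega_s$ over the cube is within $\eta$ of $\cQ$. Let $L\ge1$ bound all the $\omega_s$ on the cube, and choose an integer $M>nKL^2/\eta$.

We divide the cube into $M$ combs. For $1\le m\le M$ and a large integer $N$, put $I_m=(\frac{m-1}M,\frac mM)$, and define subsets of $(0,1)^4$ by
\begin{gather*}
V_m=\{Nx_1\in I_m+\Z\},\qquad W_m=\{x_3\in I_m\},\\
U_m=(V_m\cap\{x_2>1/N\})\cup(V_m\cap W_m)\cup(W_m\cap\{x_2<1/N\}).
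\end{gather*}
The $U_m$ are open, connected and disjoint, and each has volume $1/M$. As $N\to\infty$ their indicator functions converge weakly to $1/M$. Since $D$ is compact, we can fix $N$ so that $\dist(\int_{U_m}\omega_s\wedge\omega_s,\cQ)<2\eta/M$ for all $s$ and $m$.

For each $m$ and each point of $D$, Lemma \ref{lem:cancel} gives a path $\xi_t\in\cE(U_m)$ starting at $0$ with
\begin{equation}\label{eq:path}
\Delta(\omega_s+\xi_t,U_m)<KL^2/M,\qquad \Delta(\omega_s+\xi_1,U_m)<3K\eta/M .
\end{equation}
By upper semicontinuity and compactness of $[0,1]$, the same path works for all $s$ near that point. View $D$ as a subset of $\R^n$. Choose $\ell>0$ so small that, for each $m$, a single path works on any given cube of side $\ell$ in $D$. We also require that $\Delta(\omega_s,X)<\eta$ whenever $\dist(s,\partial D)\le\sqrt n\,\ell$.

Let $\mathcal G_m\subset\R^n$ be the union of the hyperplanes $s_j\in\ell(\Z+m/M)$, $1\le j\le n$, and put
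\[
t_m(s)=\min\big(1,\,3M\dist(s,\mathcal G_m)/\ell\big),
\]
with $t_m=1$ if $n=0$. Each coordinate $s_j$ is within $\ell/3M$ of $\ell(\Z+m/M)$ for at most one $m$. So, for each $s$, we have $t_m(s)<1$ for at most $n$ values of $m$. On each closed cube of the grid $\mathcal G_m$ contained in the interior of $D$, choose a path as in \eqref{eq:path} and set $\xi^m(s)=\xi_{t_m(s)}$. Set $\xi^m(s)=0$ elsewhere. Then $\xi(s)=\sum_m\xi^m(s)$ is a continuous map $D\to\cE(Y)$ which vanishes near $\partial D$.

We estimate the defect of $\omega_s+\xi(s)$. The complement of $[0,1]^4$ contributes less than $\eta$. If for some $m$ the point $s$ lies in no chosen cube, then $s$ is within $\sqrt n\,\ell$ of $\partial D$, so all such $U_m$ together contribute less than $\eta$. The other $U_m$ are controlled by \eqref{eq:path}. Thus
\[
\Delta(\omega_s+\xi(s),X)<\eta+\eta+3K\eta+nKL^2/M<\epsilon .
\]
Using a partition of unity on $D$, approximate $\xi$ uniformly in $L^2$ by a continuous family $da_s$, where $a_s$ is smooth, compactly supported in $Y$, and zero for $s\in\partial D$. If the approximation is close, $\omega'_s=\omega_s+da_s$ still has defect less than $\epsilon$, by upper semicontinuity and compactness.

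It remains to choose the metrics. Let $g_0[\mu_s]$ be conformal to $g_s$. For each $u\in D$, Lemma \ref{lem:inf} gives a smooth section $\nu_u$, compactly supported in $Y$, such that $|\mu_s+\nu_u|<1$ and $\Delta_{g_0[\mu_s+\nu_u]}(\omega'_s,X)<\epsilon$ for $s=u$. The same then holds for $s$ near $u$. For $u\in\partial D$ take $\nu_u=0$, and for other $u$ take the neighbourhood disjoint from $\partial D$. By Lemma \ref{lem:convex}, the inequalities survive when the $\nu_u$ are combined by a partition of unity on $D$. Let $g'_s$ be the metric in the resulting conformal class with the volume form of $g_s$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:disc}}\label{sub:exact}

Choose a continuous family of bases $w_1(s),\dots,w_b(s)$ of $H^2(X)$, with intersection matrix $J$, whose first $b^+$ members span $h(s)$. Fix disjoint closed coordinate balls $B_0,B_1\subset X\setminus C$, and let $A=C\cup B_0\cup B_1$. The complement of $A$ is connected. We take $D=\{s\in\R^n:|s|\le5\}$. The three steps below are carried out first for $n=0$, and then for $n\ge1$ using the case $n=0$.

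\medskip
\noindent\textbf{Step 1\;\;} We find a continuous family $\omega_s^0$, in the classes $w_i(s)$, which is admissible on $C$.

Let $n=0$. Choose representatives $\omega_i$ of $w_1,\dots,w_{b^+}$ which are self-dual on $C$. Consider the smooth exact forms on $X$ that are self-dual on $C$, and let $p$ be the orthogonal projection of $L^2(C)$ onto the closure of their restrictions. By \eqref{eq:GC},
\[
\Big\|(1-p)\sum v_i\omega_i\Big\|_{L^2(C)}<|v|\qquad\text{for }0\ne v\in\R^{b^+}.
\]
Subtract from $\omega_i$ one of these exact forms whose restriction is close to $p\,\omega_i$. The new forms have Gram matrix less than $I$ on $C$. Treating $h(0)^\perp$ in the same way gives $\omega^0_0$.

Let $n\ge1$. Write $\bar s=5s/|s|$, and let $g_{\bar s}$ be the given lift. Proposition \ref{prop:local}, for the ball $B_0$, extends it to a thin collar by
\[
g_s=\Theta\big(g_{\bar s},\ 5-|s|+|h(s)-h(\bar s)|^{1/3},\ h(s)\big).
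\]
Off $\partial D$ these metrics are regular on $B_0$. Pass to a slightly smaller disc and reparametrize. We may then assume that a lift $g_s$, regular on $B_0$, is given for $|s|\ge1/2$, and we need only keep its values on $\partial D$. Since $\Pi(\M)=G_C$ and $\Pi$ has local sections, $h$ lifts near every point of $D$. The harmonic representatives of the $w_i(s)$ for these local lifts are admissible on $C$. Combine them by a partition of unity on $D$, in such a way that $\omega_s^0$ is $g_s$-harmonic for $|s|\ge1$.

\medskip
\noindent\textbf{Step 2\;\;} We prepare the two balls. In oriented complex coordinates near $B_1$, define a tuple $\omega^*$ by
\[
\omega^*_i=\re(z_1^i\,dz_1\wedge dz_2)\quad(1\le i\le b^+),\qquad
\omega^*_{b^++j}=\re(z_1^{jb^+}dz_1\wedge d\bar z_2)\quad(1\le j\le b^-).
\]
These forms are closed, and are respectively self-dual and anti-self-dual for the Euclidean metric. The products $\omega_i^*\otimes\omega^*_{b^++j}$ are non-zero and homogeneous of distinct degrees, so they are linearly independent.

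By convexity there is a continuous family $\hat g_s\in\M$ which equals $g_s$ for $|s|\ge4$, agrees with $g_s$ on $B_0$ for $|s|\ge1$, and is Euclidean on $B_1$ for $|s|\le3$. Let $\phi_j:D\to[0,1]$ be continuous, equal to $0$ for $|s|\le j$ and to $1$ for $|s|\ge j+1$. For a constant $c>0$, modify $\omega_s^0$ near the balls to get a continuous family $\omega_s$ with
\[
\omega_s=\phi_1(s)\,\omega_s^0\ \text{ on }B_0,\qquad
\omega_s=\phi_4(s)\,\omega_s^0+c\,(1-\phi_2(s))\,\omega^*\ \text{ on }B_1 .
\]
To do so, take the radial primitive of the required difference on a slightly larger ball, and cut it off. This changes neither the cohomology classes, nor the forms on $C$, nor the tuples with $s\in\partial D$.

By construction $\delta_{\hat g_s}(\omega_s)=0$ on $A$. Up to $O(c^2)$, the matrix $E_A(\omega_s)$ is at most $E_C(\omega^0_s)$ when $|s|\le1$, and at most $E_A(\omega_s^0)$, computed with $g_s$, when $|s|\ge1$. Fix $c$ so small that every $\omega_s$ is admissible on $A$ for $\hat g_s$. The products $\omega_{s,i}\otimes\omega_{s,b^++j}$ are linearly independent over $B_0$ if $|s|\ge2$, and over $B_1$ if $|s|\le2$.

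\medskip
\noindent\textbf{Step 3\;\;} Apply Proposition \ref{prop:approx} to $(\hat g_s,\omega_s)$, with $\epsilon^2$ in place of $\epsilon$. We obtain $g_s'\in\M$ and $\omega'_s=(\alpha_1,\dots,\alpha_{b^+},\beta_1,\dots,\beta_{b^-})$. From now on everything is computed with $g'_s$. For $\epsilon\le1$ we have
\[
\|\alpha_i^-\|,\ \|\beta_j^+\|<\epsilon,\qquad \|\alpha_i^+\|,\ \|\beta_j^-\|<2,
\]
the latter because $[\alpha_i]^2=1$ and $[\beta_j]^2=-1$. Fix a smooth $\chi\ge0$ which is positive exactly on the interiors of $B_0$ and $B_1$. For a $b^+\times b^-$ matrix $y$ put
\[
\mu(y)=\chi\sum_{i,j} y_{ij}\langle\alpha_i,\cdot\,\rangle\beta_j,
\]
using the pointwise inner product. On the balls, the metric and the forms are those of Step 2, and do not depend on $\epsilon$. Hence $\sup|\mu(y)|=O(|y|)$. Moreover the linear map $y\mapsto(\langle\mu(y)\alpha_i,\beta_j\rangle_{L^2})$ is a weighted Gram matrix $T_s$ of the products $\alpha_i\otimes\beta_j$. So $T_s^{-1}$ is bounded independently of $s$ and $\epsilon$.

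Define $\zeta_i$ from $\alpha_i$ and $\mu(y)$ by \eqref{eq:solve}, and put
\[
F_s(y)_{ij}=-\int_X(\zeta_i+S\zeta_i)\wedge\beta_j=\langle\zeta_i,\beta_j^-\rangle-\langle S\zeta_i,\beta_j^+\rangle .
\]
Since $\|S\|\le1$ for every metric, $\|\zeta_i\|=O(|y|+\epsilon)$ for small $y$. The derivative of $\zeta_i$ in the direction $\dot y$ is $(1-\mu(y)S)^{-1}\mu(\dot y)(\alpha_i^++S\zeta_i)$. Therefore
\[
|F_s(0)|=O(\epsilon),\qquad \|dF_s(y)-T_s\|=O(|y|+\epsilon),
\]
with constants independent of $s$ and $\epsilon$. For small $\epsilon$, the map $y\mapsto y-T_s^{-1}F_s(y)$ is thus a uniform contraction of a fixed small ball about $0$. Its fixed point $y_s$ is continuous in $s$. It vanishes on $\partial D$, where $F_s(0)=0$.

At $y=y_s$ the class of $\zeta_i+S\zeta_i$ is orthogonal to $h(s)^\perp$, so it lies in the positive space $h(s)$. It also lies in the negative space $\cH^-_{g'_s}$, and so is zero. Thus each of $w_1(s),\dots,w_{b^+}(s)$ is represented by a closed form which is self-dual for $g'_s[\mu(y_s)]$. This family of metrics is the required lift. \qed

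\section{Trivializing the period map}\label{sec:trivial}

We first combine Propositions \ref{prop:local} and \ref{prop:disc} into a continuous family of retractions of $\M$ onto the fibres of $\Pi$.

\begin{prop}\label{prop:retract}
There is a continuous map $\Gamma:\M\times G_C\to\M$ with
\begin{equation}\label{eq:Gamma}
\Pi\,\Gamma(g,H)=H,\qquad\Gamma(g,\Pi(g))=g .
\end{equation}
\end{prop}

\begin{proof}
If $b^+b^-=0$, take $\Gamma(g,H)=g$. Otherwise, Proposition \ref{prop:local} gives a countable, locally finite open cover $\{O_j\}$ of $\M$, and maps $\Gamma^j$ satisfying \eqref{eq:Gamma} near the graph of $\Pi|_{O_j}$. Take a partition of unity $\{\phi_j\}$ with supports in the $O_j$. Starting from $g^{(0)}=g$, set
\[
g^{(j)}=\Gamma^j\big(g^{(j-1)},\ \Pi(g^{(j-1)})+\phi_j(g)(H-\Pi(g))\big),
\]
read as $g^{(j-1)}$ when $\phi_j(g)=0$. Near any point of the graph of $\Pi$ only finitely many steps matter, and each is defined and continuous. The final value is a map $\Gamma_0$ satisfying \eqref{eq:Gamma} on an open neighbourhood $\cN$ of the graph. Let $\cN'$ be a smaller open neighbourhood with closure in $\cN$.

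Cover $\M$ by convex open sets $V$ with $V\times\Pi(V)\subset\cN'$. As $\M$ is separable and metrizable, this cover has a countable, star-finite, open star-refinement \cite[\S\S5.1, 5.3]{eng}. Its nerve $P$ is a locally finite simplicial complex. A partition of unity gives a map $\kappa:\M\to P$, and a choice of one point in each set of the refinement gives a piecewise affine map $\iota:P\to\M$. The segment $g_t=(1-t)g+t\,\iota\kappa(g)$ satisfies $(g_t,\Pi(g))\in\cN'$ for $0\le t\le1$.

The lift $(x,H)\mapsto\Gamma_0(\iota x,H)$ is defined near the closed set $\{(x,H):(\iota x,H)\in\overline{\cN'}\}$ in $P\times G_C$. Triangulate $P\times G_C$ so finely that the lift is defined on every simplex meeting this set. Extend it over the other simplices, by induction on dimension, using Proposition \ref{prop:disc}. Call the result $\Gamma_1:P\times G_C\to\M$.

Let $\cN''$ be the set of $(g,H)$ with $(g_t,H)\in\cN'$ for all $t\in[0,1]$. It is open and contains the graph. Choose a continuous function $t:\M\times G_C\to[0,1]$ which is $0$ on the graph and $1$ near the complement of $\cN''$. Put $\Gamma(g,H)=\Gamma_0(g_{t(g,H)},H)$ on $\cN''$, and $\Gamma(g,H)=\Gamma_1(\kappa g,H)$ elsewhere. The two formulas agree at the points of $\cN''$ where $t=1$, so $\Gamma$ is continuous.
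\end{proof}

Following the idea of \cite{tor}, we next change the distance on $\M$ so that these retractions obey a uniform estimate.

\begin{lemma}\label{lem:regular}
There is a closed topological embedding of $\M$ in a separable Banach space $E$, and a continuous map $(z,H)\mapsto r_H(z)$ from $E\times G_C$ to $\M$, such that $\Pi(r_H(z))=H$ and
\begin{equation}\label{eq:regular}
\|r_H(z)-g\|\le12\|z-g\|\qquad\text{for all }z\in E,\ g\in\Pi^{-1}(H).
\end{equation}
\end{lemma}

\begin{proof}
For $V\subset\M$ put $\widehat V=\Gamma(\conv V\times\Pi(V))$, so that $V\subset\widehat V$. Convex hulls are always taken in the space of Riemannian metrics. Let $d_0$ be a complete distance function inducing the topology of $\M$. Given $d_n$, cover $\M$ by open sets $V$ for which $\widehat V$ has $d_n$-diameter at most $2^{-n}$. There is a compatible distance $d_{n+1}\ge d_n$ whose open unit balls refine this cover \cite[IX.9.4]{dug}. Put
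\[
d=\sup_{n\ge0}\min(d_n,2^{-n}).
\]
This distance is compatible, complete and at most $1$. If $V$ is a $d$-ball of radius less than $2^{-n-1}$, then $\widehat V$ has $d_n$-diameter at most $2^{-n}$, and hence $d$-diameter at most $2^{-n}$. It follows that for any closed $d$-ball $V$ of radius $\varrho>0$, the set $\widehat V$ has $d$-diameter at most $4\varrho$.

Embed $(\M,d)$ isometrically in a separable Banach space $E$. The image is closed by completeness. Dugundji's extension formula \cite[Ch.~II]{bp} extends the identity of $\M$ to a continuous map $\rho:E\to\M$ with
\[
\rho(z)\in\conv\{g'\in\M:\|g'-z\|\le2\dist(z,\M)\}.
\]
Put $r_H(z)=\Gamma(\rho(z),H)$. Suppose $\Pi(g)=H$, and let $V$ be the closed $d$-ball of radius $3\|z-g\|$ about $g$. Then $g$ and $r_H(z)$ both lie in $\widehat V$, which gives \eqref{eq:regular}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rel}]
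We have already seen that $G_C=\Pi(\M)$ and that this set is open; both are clear if $b^+b^-=0$. Let $\Sigma$ be the separable Banach space of sequences $(u_n)_{n\ge0}$ in $E$ with $\sum2^n\|u_n\|<\infty$. Define
\[
\Psi:\M\times\Sigma\longrightarrow G_C\times\Sigma,\qquad (g,u)\longmapsto(H,t),
\]
by
\[
H=\Pi(g),\qquad z_n=g+u_n,\qquad t_0=z_0,\qquad t_{n+1}=z_{n+1}-r_H(z_n),
\]
with sums taken in $E$. By \eqref{eq:regular}, $\|t_{n+1}\|\le\|u_{n+1}\|+12\|u_n\|$. So $t\in\Sigma$, and the tails of its norm series are bounded in terms of those of $u$. As each $t_n$ is continuous in $(g,u)$, it follows that $\Psi$ is continuous.

Conversely, given $(H,t)$, put $z_0=t_0$, $x_n=r_H(z_n)$ and $z_{n+1}=x_n+t_{n+1}$. Since $x_n\in\Pi^{-1}(H)$, we have $\|x_{n+1}-x_n\|\le12\|t_{n+1}\|$. So $x_n$ converges, locally uniformly in $(H,t)$, to a point $g$ of the closed set $\Pi^{-1}(H)$. Put $u_n=z_n-g$. For $n\ge1$ we have $\|u_n\|\le13\sum_{j\ge n}\|t_j\|$, and so
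\[
\sum_{n\ge N}2^n\|u_n\|\le26\sum_{j\ge N}2^j\|t_j\|\qquad(N\ge1).
\]
Thus $(g,u)\in\M\times\Sigma$ depends continuously on $(H,t)$, and $\Psi(g,u)=(H,t)$. If we start from $(H,t)=\Psi(g,u)$, the recursion returns the same $z_n$, and $r_H(z_n)\to g$ by \eqref{eq:regular}. Hence $\Psi$ is a homeomorphism over $G_C$.

Finally we absorb the extra factor $\Sigma$ by conformal invariance. Let $\M_1\subset\M$ consist of the metrics with the volume form of $g_0$, and let $F$ be the space of smooth functions vanishing on $C$. Then $(g,f)\mapsto e^fg$ identifies $\M_1\times F$ with $\M$, and $\Pi$ is independent of $f$. By the Anderson--Kadec theorem \cite[Ch.~VI]{bp}, every infinite-dimensional separable Fr\'echet space is homeomorphic to $\ell^2$. This applies to $F$, $\Sigma$ and $F\times\Sigma$. We obtain homeomorphisms over $G_C$:
\[
\M\cong\M_1\times F\cong\M_1\times F\times\Sigma\cong\M\times\Sigma\cong G_C\times\Sigma\cong G_C\times\ell^2 .
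\]
This proves Theorem \ref{thm:rel}. Theorem \ref{thm:main} follows, since $G_\emptyset=\Gr^+(H^2(X))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:frozen}]
If the restriction is zero, every class has a representative vanishing on $C$, so $G_C$ is the whole Grassmannian. If not, then by Poincar\'e duality some class $w\ne0$ has a representative supported in $C$. The $L^2$ norm of its harmonic representative is then bounded on $\Met(X,C)$. The square of this norm is $w_+^2-w_-^2$, where $w=w_++w_-$ is the decomposition along the period $H$ and its complement. This function of $H$ is unbounded on $\Gr^+(H^2(X))$, as one sees from hyperbolic rotations in a plane of signature $(1,1)$ containing $w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Construct the family one cell at a time. The bundle is trivial when pulled back to a closed cell, so by Theorem \ref{thm:main} each step asks to extend a map $\partial D\to\ell^2$ over $D$. This is always possible. For uniqueness, argue in the same way over the product of the base with $[0,1]$.
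\end{proof}

\appendix
\section{Perturbing near a critical point}\label{app}

Here we prove Proposition \ref{prop:local}. We use perturbations for which the linear term of \eqref{eq:Z} is negligible and the quadratic term can be prescribed. They are built once on $\R^4$, and then placed in $B$ at a small scale.

\medskip
\noindent\textbf{The flat model}

\smallskip
\noindent On Euclidean $\R^4$, let $S_0$ be the isometry of $L^2$ spaces with $S_0(d^-a)=d^+a$. It is the Fourier multiplier
\[
\sigma(\xi)=R(\xi)/|\xi|^2:\Lambda^-\to\Lambda^+,\qquad R(\xi)\beta=2\,\xi\wedge\iota_\xi\beta-|\xi|^2\beta .
\]
Indeed, on $\Lambda^2$ this formula for $\sigma(\xi)$ is minus the action of a reflection, so it exchanges $\Lambda^+$ and $\Lambda^-$, and it fixes the forms $\xi\wedge a$. The entries of $R$ are harmonic quadratic polynomials, and $\iota_\xi R(\xi)\beta=|\xi|^2\iota_\xi\beta$.

Fix $k\ge0$. Let $\cP^+$ and $\cP^-$ be the spaces of closed self-dual and anti-self-dual forms with polynomial coefficients of degree at most $k$. Such forms are coclosed and have harmonic coefficients. Let $\mathcal S$ be the space of real Schwartz functions $m:\R^4\to\Hom(\Lambda^+,\Lambda^-)$ whose Fourier transform has compact support in $\R^4\setminus\{0\}$. For $m\in\mathcal S$ define $q(m)\in(\cP^+\otimes\cP^-)^*$ by
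\[
q(m)(\alpha\otimes\beta)=\langle S_0(m\alpha),m^*\beta\rangle_{L^2}.
\]
Neither $S_0$ nor multiplication by a polynomial enlarges Fourier supports. So $q$ is additive on functions with disjoint Fourier supports.

\begin{lemma}\label{lem:symbol}
Let $L\neq0$ be a homogeneous polynomial on $\R^4$ of degree $l$, with values in $\Hom(\Lambda^-,\Lambda^+)$, such that $L\beta$ is a closed form for every constant $\beta\in\Lambda^-$. Write $L(u)=\sum_{|\gamma|=l}L_\gamma u^\gamma$. Then there are $\xi\ne0$ and $\nu\in\Hom(\Lambda^+,\Lambda^-)\otimes\mathbb C$ with
\[
T_L(\xi,\nu):=\re\Big((-i)^l\sum_\gamma\tr\big(\bar\nu\,\partial^\gamma\sigma(\xi)\,\nu\,L_\gamma\big)\Big)>0 .
\]
\end{lemma}

\begin{proof}
Use orthonormal bases, with indices $a,a'$ for $\Lambda^+$ and $b,b'$ for $\Lambda^-$. Then $T_L(\xi,\cdot)$ is a Hermitian form, in which the coefficient of $\bar\nu_{ba}\nu_{b'a'}$ is
\begin{equation}\label{eq:herm}
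\tfrac12(-i)^l\big(L_{a'b}(\partial)\sigma_{ab'}+(-1)^lL_{ab'}(\partial)\sigma_{a'b}\big)(\xi).
\end{equation}
Its trace is a constant multiple of $\sum_{a,b}L_{ab}(\partial)\sigma_{ab}$. We claim that this has mean zero on the unit sphere. The pairing
\[
(f,h)\longmapsto\int_{S^3}f(\partial)\big(h/|\xi|^2\big)
\]
between homogeneous harmonic polynomials of degrees $l$ and $2$ is $O(4)$-invariant. By Schur's lemma it vanishes unless $l=2$, when it is a multiple of $h(\partial)f$. In that case $\sum R_{ab}(\partial)L_{ab}=0$, because the transpose of $R$ is given by the same formula as $R$, and the corresponding differential operator kills forms which are closed and coclosed. This proves the claim.

Suppose now that $T_L\le0$ everywhere. Then its trace vanishes identically, hence so does $T_L$, and hence so does \eqref{eq:herm}. For polynomials $f,h$ with $f$ homogeneous of degree $l$,
\[
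|\xi|^{2l+2}f(\partial)\big(h/|\xi|^2\big)\equiv(-2)^l\,l!\,f(\xi)h(\xi)\pmod{|\xi|^2}.
\]
So for all $\beta,\beta'\in\Lambda^-$ we have
\[
L(\xi)\beta\otimes R(\xi)\beta'+(-1)^lR(\xi)\beta\otimes L(\xi)\beta'\equiv0\pmod{|\xi|^2}.
\]
Applying $\iota_\xi$ to the first factor gives $\iota_\xi L(\xi)\beta\otimes R(\xi)\beta'\equiv0$. Both factors have harmonic coefficients. For the first, this is because $L\beta$ is coclosed and has harmonic coefficients. The polynomial $|\xi|^2$ is irreducible and divides no non-zero harmonic polynomial, so $\iota_\xi L(\xi)\beta=0$. Cartan's formula for the radial vector field now gives $(l+2)L\beta=0$ for every $\beta$, a contradiction.
\end{proof}

Fix a Euclidean norm on the forms with polynomial coefficients of degree at most $k$, and give bilinear forms the operator norm.

\begin{lemma}\label{lem:model}
There is a finite-dimensional subspace $W\subset\mathcal S$ and a smooth map $y\mapsto m(y)\in W$, defined near the closed unit ball of $(\cP^+\otimes\cP^-)^*$, such that $q(m(y))=y$.
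\end{lemma}

\begin{proof}
Let $0\ne\lambda=\sum_j\alpha_j\otimes\beta_j\in\cP^+\otimes\cP^-$. The matrix $\sum_j\alpha_j(x+u)\beta_j(x)^{T}$ is a non-zero polynomial in $(x,u)$. Let $L_x(u)$ be its homogeneous part of lowest degree $l$ in $u$. Whenever $L_x\neq0$, it satisfies the hypothesis of Lemma \ref{lem:symbol}.

Take $\xi\neq0$, a complex $\nu$, and a real Schwartz function $\varphi$ with compactly supported Fourier transform. For large $N$, the function
\[
m_N(x)=2\varphi(x)\re(e^{iN\xi\cdot x}\nu)
\]
lies in $\mathcal S$, with Fourier support within a bounded distance of $\pm N\xi$. In $q(m_N)$ the terms containing $e^{\pm2iN\xi\cdot x}$ then integrate to zero. By the Leibniz rule for Fourier multipliers, which is a finite sum since $\alpha_j$ is a polynomial,
\[
q(m_N)(\lambda)=2\re\sum_\gamma\frac{(-i)^{|\gamma|}}{\gamma!}\int\varphi\,
\tr\Big(\bar\nu\,\big[(\partial^\gamma\sigma)(N\xi-i\partial)\varphi\big]\,\nu\sum_j\partial^\gamma\alpha_j\,\beta_j^T\Big)dx .
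\]
The terms with $|\gamma|<l$ vanish. By homogeneity, $N^{|\gamma|}(\partial^\gamma\sigma)(N\xi-i\partial)\varphi\to\partial^\gamma\sigma(\xi)\varphi$ in the Schwartz topology. Hence
\[
\lim_{N\to\infty}N^l\,q(m_N)(\lambda)=2\int\varphi(x)^2\,T_{L_x}(\xi,\nu)\,dx .
\]
By Lemma \ref{lem:symbol} there are $x_0,\xi,\nu$ with $T_{L_{x_0}}(\xi,\nu)>0$, and we may take them rational. Since $T_{L_x}(\xi,\nu)$ is a polynomial in $x$, the limit is positive for $\varphi(x)=\varphi_0((x-x_0)/\varrho)$, where $\varphi_0\neq0$ is fixed and $\varrho>0$ is small and rational.

List the countably many triples $(\xi,\nu,\varphi)$ of this form, each one infinitely often. Attach to them values of $N$ tending to infinity so quickly that the resulting functions lie in $\mathcal S$ and have disjoint Fourier supports. For every $\lambda\ne0$, one of these functions has $q(m)(\lambda)>0$. By compactness of the unit sphere, finitely many of them, say $m^1,\dots,m^p$, already have this property. The convex cone generated by the $q(m^j)$ is therefore the whole space. In particular it contains $-\sum q(m^j)$, so after rescaling the $m^j$ by positive constants we have $\sum q(m^j)=0$. Then
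\[
q\Big(\sum_j\sqrt{1+t_j}\,m^j\Big)=\sum_jt_j\,q(m^j)\qquad(|t_j|<1).
\]
The right side is a surjective linear function of $t$. A linear right inverse defines $m(y)$ for small $y$. Replacing $m(y)$ by $c^{-1/2}m(cy)$, with $c$ small, extends its domain past the unit ball.
\end{proof}

\noindent\textbf{Comparison with the flat model}

\smallskip
\noindent Let $o$ be the centre of $B$. Let $O_k\subset\M$ be the set of metrics for which no non-zero harmonic $2$-form has vanishing $k$-jet at $o$. These sets are open and increase with $k$. They cover $\M$, by unique continuation and the finite dimension of $H^2(X)$. Fix $k$ so that $O_k$ contains the given compact set, and take $W$ and $m(y)$ from Lemma \ref{lem:model}.

Fix $g_1\in O_k$. Below, constants are uniform for $g$ near $g_1$ and for $m,m'$ in a bounded subset of $W$. The symbol $o(1)$ refers to the limit $(g,r)\to(g_1,0)$.

Start with oriented coordinates on $B$ centred at $o$, and change them by the positive square root of the matrix $g(o)$. This gives coordinates $x$ in which $g(o)$ is Euclidean. The positive square root of the matrix $g/(\det g)^{1/4}$ defines a coframe, and so trivializations of $\Lambda^\pm_g$ over $B$. They are standard at $o$, they turn the $L^2$ inner product into the Euclidean one, and they depend continuously on $g$. Fix a cutoff $\chi$, supported in the interior of $B$ and equal to $1$ near $o$. In these trivializations, for $0<r\le1$, put
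\[
m_r(x)=\chi(x)\,m(x/r)\quad(m\in W),\qquad (U_r\zeta)(x)=r^2\zeta(rx).
\]
The map $U_r$ is an $L^2$ isometry from forms supported in $B$ to forms on $\R^4$, and $U_r(m_r\alpha)=m\,U_r(\chi\alpha)$.

For $\alpha\in\cH_g^\pm$, let $j_r\alpha$ be the Taylor polynomial of degree $k$ of $U_r(\chi\alpha)$ at $0$. The definition of $O_k$ and Taylor's theorem give
\begin{equation}\label{eq:jet}
\|\alpha\|\le c\,r^{-k-2}|j_r\alpha|,\qquad |U_r(\chi\alpha)(x)-j_r\alpha(x)|\le c\,r|x|^{k+1}|j_r\alpha|\quad(x\in\R^4).
\end{equation}
Normalize $|j_r\alpha|=1$ and let $(g,r)\to(g_1,0)$. Any limit of $j_r\alpha$ is then a locally uniform limit of pullbacks of $\alpha$ by dilations, so it is closed. Hence, if $\pi_r\alpha$ is the orthogonal projection of $j_r\alpha$ to $\cP^\pm$, then $|j_r\alpha-\pi_r\alpha|=o(1)|j_r\alpha|$. In particular $\pi_r$ is injective for $(g,r)$ near $(g_1,0)$. As $m$ decays rapidly, \eqref{eq:jet} gives
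\begin{equation}\label{eq:L2}
\|U_r(m_r\alpha)-m\,\pi_r\alpha\|=o(1)|\pi_r\alpha|,\qquad\|m_r\alpha\|\le c\,|\pi_r\alpha|
\end{equation}
for $\alpha\in\cH_g^+$. The same holds for $m_r^*\beta$ with $\beta\in\cH^-_g$.

Next suppose that $\zeta,\eta$ are supported in $B$, with $U_r\zeta\to\zeta_0$ and $U_r\eta\to\eta_0$ in $L^2$ along a sequence $(g,r)\to(g_1,0)$. We claim that $\langle S_g\zeta,\eta\rangle\to\langle S_0\zeta_0,\eta_0\rangle$. The forms $d^-a$, with $a$ compactly supported, are dense in $L^2(\R^4,\Lambda^-)$, since $\R^4$ has no $L^2$ harmonic forms. As $\|S_g\|\le1$, it suffices to treat $\zeta_0=d^-a$ and $\zeta=d_g^-a_r$, where $a_r$ is the pullback of $a$ by $x\mapsto x/r$. In that case $S_g\zeta=d^+_ga_r$ and $U_r(d_g^\pm a_r)\to d^\pm a$, which proves the claim. Combining it with \eqref{eq:L2}, and passing to subsequences in the finite-dimensional spaces $W$ and $\cP^\pm$, we obtain
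\begin{equation}\label{eq:quad}
\langle S_g(m_r\alpha),(m'_r)^*\beta\rangle=\langle S_0(m\,\pi_r\alpha),(m')^*\pi_r\beta\rangle+o(1)|\pi_r\alpha||\pi_r\beta| .
\end{equation}

Finally, all moments of a function in $\mathcal S$ vanish. Subtracting a Taylor polynomial from $\chi\,\alpha\otimes\beta$ therefore shows that
\begin{equation}\label{eq:lin}
|\langle m_r\alpha,\beta\rangle|\le c_n\,r^n\|\alpha\|\|\beta\|\qquad\text{for every }n .
\end{equation}
Here the neighbourhood of $g_1$ on which $c_n$ is uniform may depend on $n$.

\medskip
\noindent\textbf{Proof of Proposition \ref{prop:local}}

\smallskip
\noindent\textbf{Step 1\;\;} We choose the scale $r$ in terms of $g$ and $\epsilon$. Let $\lambda(g,r)$ be the maximum of $|\langle m_r\alpha,\beta\rangle|$ over unit vectors $m\in W$, $\alpha\in\cH^+_g$ and $\beta\in\cH^-_g$. Put
\[
e(g,r)=\exp(-1/r)+\sup_{0<r'\le r}(r')^{-2k-4}\lambda(g,r').
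\]
By \eqref{eq:lin}, this function is continuous, and $e(g,r)\le c_nr^n$ for every $n$, locally uniformly in $g$. It is strictly increasing in $r$, and $e(g,1)>1/4$. So for $0<\epsilon\le1/2$ the equation $e(g,r)=\epsilon^2$ defines a continuous function $r=r(g,\epsilon)$. From $\exp(-1/r)\le\epsilon^2\le c_nr^n$ we get
\begin{equation}\label{eq:scale}
r\to0,\qquad \epsilon\,r^{-n}\to0\ \text{ for every }n,\qquad\text{as }(g,\epsilon)\to(g_1,0).
\end{equation}

\smallskip
\noindent\textbf{Step 2\;\;} We solve for the period. Given a bilinear form $y$ on $\cH^+_g\times\cH_g^-$, let $\tilde y$ be the bilinear form on $\cP^+\times\cP^-$ with $\tilde y(\pi_r\alpha,\pi_r\beta)=y(\alpha,\beta)$ which vanishes when either argument is orthogonal to the image of $\pi_r$. Put $|y|_r=|\tilde y|$. By \eqref{eq:jet}, $|y|_r\le c\,r^{-2k-4}\|y\|$. For $|y|_r\le1$ set
\[
\mu(y)=\epsilon\,m(\tilde y)_r .
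\]
Consider the expansion \eqref{eq:Z} of $\epsilon^{-2}Z_g(\epsilon m_r)$ as a function of $m\in W$, measured in the norm $|\cdot|_r$. The linear term has size at most $c\,\epsilon^{-1}e(g,r)=c\,\epsilon$. By \eqref{eq:quad}, the quadratic term differs from $q(m)(\pi_r\alpha\otimes\pi_r\beta)$ by a quadratic function of size $o(1)$. By \eqref{eq:L2} and $\|S\|\le1$, the sum of the higher terms is $O(\epsilon)$, and so is its derivative in $m$. Since $q(m(\tilde y))=\tilde y$, we conclude that
\[
\epsilon^{-2}Z_g(\mu(y))=y+\mathcal R(y),
\]
where $\mathcal R$ tends to zero in $C^1$ on the ball $|y|_r\le1$ as $(g,\epsilon)\to(g_1,0)$.

If $|H-\Pi(g)|\le\epsilon^3$, then $H$ is the graph of a map $\cH_g^+\to\cH_g^-$ whose bilinear form $z$ satisfies $\|z\|\le c\,\epsilon^3$. So $|\epsilon^{-2}z|_r\le c\,\epsilon\,r^{-2k-4}$, which tends to zero by \eqref{eq:scale}. For $(g,\epsilon)$ near $(g_1,0)$, the map $y\mapsto\epsilon^{-2}z-\mathcal R(y)$ is thus a uniform contraction of the unit ball into its interior. By compactness, this holds for all $g$ in a neighbourhood $O$ of the given compact set and all $0<\epsilon\le\epsilon_0$. Let $y$ be the unique fixed point, and define
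\[
\Theta(g,\epsilon,H)=g[\mu(y)]\quad(\epsilon>0),\qquad\Theta(g,0,\Pi(g))=g .
\]
This metric equals $g$ outside $B$, so it lies in $\M$. Its period is $H$, and it depends continuously on $(g,\epsilon,H)$ for $\epsilon>0$. Since $\|\mu(y)\|_{C^n}\le c_n\,\epsilon\,r^{-n}$, continuity at $\epsilon=0$ follows from \eqref{eq:scale}.

\medskip
\noindent\textbf{Step 3\;\;} Let $\epsilon>0$. The smooth family of metrics $y'\mapsto g[\mu(y')]$ is constant outside $B$, and its period has invertible derivative at $y'=y$. So the derivative of $\Pi_X$ at $\Theta(g,\epsilon,H)$ is onto, even on variations supported in $B$. By the linear term of \eqref{eq:Z} at this metric, no non-zero element of $\cH^+\otimes\cH^-$ can vanish pointwise on $B$. Thus $\Theta(g,\epsilon,H)$ is regular on $B$. \qed

\begin{thebibliography}{AKS62}\small

\bibitem[AS96]{as} A.~Agrachev and A.~Sarychev, \emph{Abnormal sub-Riemannian geodesics: Morse index and rigidity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{13} (1996), 635--690.

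\bibitem[AKS62]{aks} N.~Aronszajn, A.~Krzywicki and J.~Szarski, \emph{A unique continuation theorem for exterior differential forms on Riemannian manifolds}, Ark. Mat. \textbf{4} (1962), 417--453.

\bibitem[ADK05]{adk} D.~Auroux, S.~Donaldson and L.~Katzarkov, \emph{Singular Lefschetz pencils}, Geom. Topol. \textbf{9} (2005), 1043--1114.

\bibitem[BP75]{bp} C.~Bessaga and A.~Pe{\l}czy\'nski, \emph{Selected topics in infinite-dimensional topology}, PWN, Warsaw, 1975.

\bibitem[DK90]{dk} S.~Donaldson and P.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[DS89]{ds} S.~Donaldson and D.~Sullivan, \emph{Quasiconformal 4-manifolds}, Acta Math. \textbf{163} (1989), 181--252.

\bibitem[Dug66]{dug} J.~Dugundji, \emph{Topology}, Allyn and Bacon, 1966.

\bibitem[Eng89]{eng} R.~Engelking, \emph{General topology}, 2nd ed., Heldermann, 1989.

\bibitem[GK04]{gk} D.~Gay and R.~Kirby, \emph{Constructing symplectic forms on 4-manifolds which vanish on circles}, Geom. Topol. \textbf{8} (2004), 743--777.

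\bibitem[Hir76]{hirsch} M.~Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem[Kat03]{katz} M.~Katz, \emph{Four-manifold systoles and surjectivity of period map}, Comment. Math. Helv. \textbf{78} (2003), 772--786.

\bibitem[LeB26]{lebrun} C.~LeBrun, \emph{An overview of Einstein 4-manifolds}, arXiv:2609.03033.

\bibitem[LL01]{liliu} T.-J.~Li and A.-K.~Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. \textbf{58} (2001), 331--370.

\bibitem[Mor25]{morelli} G.~Morelli, \emph{The surjectivity of the period map}, Master's thesis, LMU Munich, 2025.

\bibitem[Sca23]{scaduto} C.~Scaduto, \emph{Metric stretching and the period map for smooth 4-manifolds}, arXiv:2309.16820.

\bibitem[Tor74]{tor} H.~Toru\'nczyk, \emph{Absolute retracts as factors of normed linear spaces}, Fund. Math. \textbf{86} (1974), 53--67.

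\bibitem[TW89]{tw} H.~Toru\'nczyk and J.~West, \emph{Fibrations and bundles with Hilbert cube manifold fibers}, Mem. Amer. Math. Soc. \textbf{80} (1989), no.~406.

\bibitem[Whi84]{white} B.~White, \emph{Mappings that minimize area in their homotopy classes}, J. Differential Geom. \textbf{20} (1984), 433--446.

\end{thebibliography}

\end{document}
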